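\documentclass[letterpaper]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\non}{non}
\newcommand{\cofN}{\cof(\mathcal N)}
\newcommand{\rr}{\mathfrak r}
\newcommand{\loc}{\mathfrak l}
\newcommand{\homm}{\mathfrak{hom}}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\rest}{{\restriction}}

\begin{document}

\title{Simple cardinal invariants can require large cardinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The order $\cofN<\rr<\loc<\homm$ of four simple cardinal characteristics is consistent relative to a strong cardinal, and it implies that there is an inner model with a measurable cardinal.
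\end{abstract}
\maketitle

\section{Introduction}

Countably many infinite subsets of $\omega$ can be split by a single set, but no set splits all of them. The least size of a family that cannot be split is the reaping number $\rr$, a typical cardinal characteristic of the continuum. Given several characteristics, one would like to know in which orders they can appear. Such an order is called a constellation.

Many characteristics have the form $\min\{|Y|:\forall x\,\exists y\in Y\ xRy\}$ for a closed relation $R$. These are the $\Pi^0_1$ characteristics of Blass~\cite{Bl93}, and we call them simple. Goldstern and Shelah~\cite{GS} separated $\aleph_1$ many of them, and Kellner~\cite{Ke} separated continuum many. Further families were separated in~\cite{KS,CKM}. All these models are forcing extensions of an arbitrary model of GCH.

Some difficult constellations were first obtained from large cardinals. Shelah~\cite{Sh700} forced $\mathfrak d<\mathfrak a$ with a measurable, and Cicho\'n's maximum was forced with four strongly compact cardinals~\cite{GKS}. In both cases the hypothesis was then removed~\cite{Sh700,GKMS}. Statements that explicitly mention cardinals such as $\cof([\aleph_\omega]^{\aleph_0})$ can of course need large cardinals (see~\cite{GG} for their interplay with $\mathfrak d$). But to our knowledge, no consistent constellation of simple, or even Borel, characteristics was known to need them.

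We show that there is such a constellation:
\begin{quote}
The statement $\cofN<\rr<\loc<\homm$ is consistent relative to a strong cardinal. It implies that there is an inner model with a measurable cardinal.
\end{quote}
Here $\loc$ is the number of binary trees needed to cover $3^\omega$, and $\homm$ is the characteristic associated with Ramsey's theorem (see~\ref{def:char}). In particular this constellation holds in no forcing extension of $L$, so no method that works over every model of GCH can produce all consistent orders of simple characteristics. Our two bounds for the consistency strength do not match, and the exact strength remains open.

The lower bound is a short consequence of an inequality of Brendle and Just. The work lies in the consistency proof. The products in~\cite{GS,Ke} produce only values $\kappa$ with $\kappa^{\aleph_0}=\kappa$ in the ground model, because a real depends on countably many coordinates. We need two values $\rho<\lambda<\rho^{\aleph_0}$. We therefore let the coordinates of a product depend on each other, as far as a Noetherian topology on the index set permits. Then every real has a witness that is computed from \emph{finitely} many coordinates. For $\rr$, this requires an extension of the Halpern--L\"auchli theorem~\cite{HL} to Noetherian spaces. The topology is a well-founded variant of Todorcevic's cofinal Kurepa families~\cite{To}. We construct it from squares and pcf scales, in a model where the singular cardinal hypothesis fails.

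\section{The theorem and the forcing}

\begin{Def}\label{def:char}
\begin{itemize}
\item $\rr$ is the least size of a family $\mathcal R\subseteq[\omega]^{\aleph_0}$ such that every $x\in2^\omega$ is almost constant on a member of $\mathcal R$. For $\rr_\sigma$ we require that any countably many $x$ are almost constant on the same member.
\item $\homm$ is the least size of a family of infinite sets that contains a homogeneous set for every coloring $[\omega]^2\to2$.
\item A tree $T\subseteq3^{<\omega}$ is binary if no node has three immediate successors. $\loc$ is the least number of binary trees whose branches cover $3^\omega$ (cf.~\cite{NR}).
\item $\mathcal N$ and $\mathcal M$ are the null and the meager ideal.
\end{itemize}
\end{Def}

The characteristics $\cofN$, $\rr$, $\loc$ and $\homm$ are simple. For $\cofN$ use the characterization by slaloms~\cite{BJ}; for $\rr$ note that the word ``almost'' can be dropped. We will use $\homm=\max(\mathfrak d,\rr_\sigma)$, see~\cite[Section 3]{Bl10}, and $\mathfrak d,\non(\mathcal M)\le\cofN$.

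\begin{Thm}\label{thm:main}
\begin{enumerate}
\item If $\cofN<\rr<\loc<\homm$, then there is an inner model with a measurable cardinal.
\item Let $i<j<m<\omega$. Relative to a strong cardinal, it is consistent that
\[
\cofN=\aleph_1,\quad \rr=\aleph_{\omega+i},\quad \loc=\aleph_{\omega+j},\quad
\rr_\sigma=\homm=2^{\aleph_0}=\aleph_{\omega+m}.
\]
\end{enumerate}
\end{Thm}

For $i>0$ all these values are regular. Part (1) rests on the following inequality of Brendle and Just (see~\cite{Br}), whose proof we recall.

\begin{Lem}\label{lem:BJ}
$\rr_\sigma\le\max(\cof([\rr]^{\aleph_0}),\non(\mathcal M))$.
\end{Lem}

\begin{proof}
By repeatedly copying a reaping family into its own members, we get a family $\mathcal R$ of size $\rr$ such that for all $A\in\mathcal R$ and $x\in2^\omega$, $x$ is constant on some $B\subseteq A$ in $\mathcal R$. By Shelah~\cite{Sh420} there is a stationary subset of $[\mathcal R]^{\aleph_0}$ of size $\cof([\rr]^{\aleph_0})$. For each $C$ in it, choose a nonmeager set of size at most $\non(\mathcal M)$ in the Polish space of weakly decreasing sequences from $C$. Choose a pseudointersection of each of these sequences.

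Given $(x_n)_{n\in\omega}$, there is a $C$ in the stationary set such that for all $n$, every member of $C$ has a subset in $C$ on which $x_n$ is constant. Comeager many decreasing sequences from $C$ contain such a set for every $n$. So all $x_n$ are almost constant on one of the chosen pseudointersections.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
The assumption and the lemma give $\rr^+<\homm=\rr_\sigma\le\cof([\rr]^{\aleph_0})$. Suppose that there is no inner model with a measurable. By Dodd and Jensen~\cite{DJ}, every countable subset of $\rr$ is then contained in a set of size at most $\aleph_1$ from the core model. The core model satisfies GCH, so it has at most $\rr^+$ subsets of $\rr$. Since $\cof([\aleph_1]^{\aleph_0})=\aleph_1$, we get $\cof([\rr]^{\aleph_0})\le\rr^+$, a contradiction.
\end{proof}

\begin{Def}
A family $\K$ of countable subsets of $\lambda$ is Noetherian if:
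\begin{itemize}
\item $\K$ contains the finite sets and is closed under $\cup$ and $\cap$.
\item Every countable subset of $\lambda$ is contained in a member of $\K$.
\item Every member of $\K$ has only countably many subsets in $\K$.
\item $\K$ has no infinite strictly decreasing sequence.
\end{itemize}
\end{Def}

The trace of a Noetherian family on a subset of $\lambda$ is Noetherian. So part (2) follows from the next two theorems, with $\rho=\aleph_{\omega+i}$ and $\lambda=\aleph_{\omega+j}$.

\begin{Thm}\label{thm:forcing}
Assume that CH holds, that $\rho<\lambda$ are uncountable cardinals, and that $\K$ is a Noetherian family on $\lambda$. Then there is a proper $\aleph_2$-cc forcing $P$ which forces
\[
\cofN=\aleph_1,\quad \rr=\rho,\quad \loc=\lambda,\quad
\rr_\sigma=\homm=(\rho^{\aleph_0})^V,\quad 2^{\aleph_0}=(\lambda^{\aleph_0})^V.
\]
\end{Thm}

\begin{Thm}\label{thm:ground}
Let $2\le m<\omega$. Relative to a strong cardinal, it is consistent that CH holds, $\aleph_\omega^{\aleph_0}=\aleph_{\omega+m}$, and there is a Noetherian family on $\aleph_{\omega+m}$.
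\end{Thm}

Theorem~\ref{thm:ground} is proved in Section~\ref{sec:ground}. Until then we work under the assumptions of Theorem~\ref{thm:forcing}.

A \emph{place} is a pair $(\alpha,i)\in\lambda\times\omega$. It lies in column $\alpha$, and we also say that it lies in $A\subseteq\lambda$ if $\alpha\in A$. The columns $\alpha<\rho$ are binary and the others are ternary. For a set $I$ of places, $\Omega(I)$ is the compact space of functions on $I$ with values in $2$ on binary columns and in $3$ on ternary columns. We write $x\rest A$ for the restriction of $x$ to the places in $A$.

\begin{Def}\label{def:system}
Let $N\in\K$ and $I\subseteq N\times\omega$. A \emph{system} $p$ on $I$ consists of a set $F^p\subseteq I$ of \emph{free} places and a continuous map $p:\Omega(F^p)\to\Omega(I)$ with $p(z)\supseteq z$. A free place $k$ \emph{influences} a place $t$ if $p(z)(t)$ depends on $z(k)$. We require:
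\begin{enumerate}
\item[(a)] Every column in $N$ contains infinitely many free places.
\item[(b)] For each $A\in\K$, only finitely many free places outside $A$ influence a place in $A$.
\item[(c)] In a binary column, all but finitely many non-free places have a constant value.
\item[(d)] In a ternary column $\alpha$, only finitely many free places $(\alpha,i)$ influence a place $(\alpha,j)$ with $j<i$.
\end{enumerate}
The range of $p$ is denoted by $[p]$.
\end{Def}

By continuity, each place is influenced by finitely many free places.

\begin{Def}
A condition $p\in P$ is a system on $N^p\times\omega$ for some $N^p\in\K$. We set $q\le p$ if $N^q\supseteq N^p$, $F^q\cap(N^p\times\omega)\subseteq F^p$, and $x\rest N^p\in[p]$ for all $x\in[q]$.
\end{Def}

Extensions are obtained by substitution. Let $p\in P$, let $N\supseteq N^p$ be in $\K$, and let $r$ be a system on $F^p\cup((N\setminus N^p)\times\omega)$. Define $p\circ r$ on $\Omega(F^r)$ by $z\mapsto r(z)\cup p(r(z)\rest F^p)$.

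\begin{Lem}
$p\circ r$ is a condition below $p$, and every $q\le p$ has this form.
\end{Lem}

\begin{proof}
Items (a) and (c) are immediate. For (b), the places in $A$ depend in $p$ only on free places in $A$ and finitely many others. In $r$, all of these together depend only on free places in $A$ and finitely many others.

For (d), apply (b) to $\{\alpha\}$. Apart from a finite set that does not depend on $j$, the place $(\alpha,j)$ is influenced in $p$ only by places $(\alpha,j')$ with $j'\le j$. The same holds in $r$, hence in the composition.

Given $q\le p$, we obtain $r$ by omitting from $q$ the non-free places of $p$.
\end{proof}

If $E\subseteq F^p$ is finite and $h\in\Omega(E)$, then $p\wedge h\le p$ is obtained by giving the places in $E$ the constant values $h$. These conditions, for $h\in\Omega(E)$, are predense below $p$. We can also add new columns in which all places are free. So $P$ adds an $s\in\Omega(\lambda\times\omega)$ with $s\rest N^p\in[p]$ for all $p$ in the generic filter. We set $s_\alpha(i)=s(\alpha,i)$, and for binary $\alpha$ we set $c_\alpha(j)=\sum_{i\le j}s_\alpha(i)\bmod2$.

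\section{Preservation of cardinals, $\rho\le\rr$ and $\lambda\le\loc$}

\begin{Lem}
$P$ is $\aleph_2$-cc.
\end{Lem}

\begin{proof}
Given $\aleph_2$ many conditions, we can assume by CH that the sets $N^p$ form a $\Delta$-system. Its root $R$ is in $\K$. By (b), after making finitely many free places constant in each condition, no place outside $R$ influences a place in $R$. Then each condition restricts to a system on $R\times\omega$, and there are at most $\aleph_1$ such systems. If $p$ and $q$ have the same restriction, their union is a system on $(N^p\cup N^q)\times\omega$ which extends both.
\end{proof}

We say that $p$ \emph{reads} a name $\tau$ for a real if $p$ forces $\tau=\varphi(s\rest N^p)$ for a continuous function $\varphi$ on $[p]$ in the ground model. We also regard $\varphi$ as a function on $\Omega(F^p)$.

\begin{Lem}
$P$ is proper and has the Sacks property, and every name for a real is read by densely many conditions. So $P$ preserves cardinals and forces $\cofN=\aleph_1$ and $2^{\aleph_0}=(\lambda^{\aleph_0})^V$.
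\end{Lem}

\begin{proof}
For finite $E\subseteq F^p$, write $q\le_Ep$ if $q=p\circ r$, where the places in $E$ are free in $r$ and influence no other place in $r$. In this case a place $k\in E$ influences in $q$ only places that it influences in $p$. The relation $\le_E$ is transitive.

\textbf{Meeting one dense set.} Let $D$ be open dense and $h\in\Omega(E)$. Choose $(p\wedge h)\circ r\in D$. Add the places of $E$ to $r$ as free places without further influence. This gives $q\le_Ep$ with $q\wedge h\in D$. Doing this for each $h$ in turn, we get $q\le_Ep$ with $q\wedge h\in D$ for all $h\in\Omega(E)$.

\textbf{Fusion.} Let $M$ be a countable elementary submodel of a large $H(\chi)$, and let $p_0\in P\cap M$ with $N^{p_0}\neq\emptyset$. Choose $N\in\K$ containing $M\cap\lambda$. List the subsets of $N$ in $\K$ as $(A_n)$, the places in $N$ as $(t_n)$, and the open dense sets in $M$ as $(D_n)$. Set $E_0=\emptyset$. Given $p_n$ and $E_n$, choose $p_{n+1}\le_{E_n}p_n$ in $M$ such that:
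\begin{itemize}
\item $p_{n+1}\wedge h\in D_n$ for all $h\in\Omega(E_n)$.
\item Those $t_j$, $j\le n$, that lie in $N^{p_{n+1}}$ are influenced only by places in $E_n$.
\end{itemize}
For the second item, make finitely many free places constant. Next pick a column $\alpha\in N^{p_{n+1}}$, in such a way that each column of $\bigcup_nN^{p_n}$ is picked infinitely often. By (b)--(d), column $\alpha$ has a free place $k\notin E_n$ which in $p_{n+1}$
\begin{itemize}
\item influences no place in $A_j$, whenever $j\le n$ and $\alpha\notin A_j$;
\item influences no other place of column $\alpha$ if $\alpha$ is binary, and no earlier one if $\alpha$ is ternary.
\end{itemize}
Set $E_{n+1}=E_n\cup\{k\}$.

The value at each place in $\bigcup_nN^{p_n}$ is eventually a fixed function of finitely many places in $\bigcup_nE_n$. This defines $q$ on these columns. On the other columns of $N$ all places are free. The influence of a chosen place never grows, so $q$ satisfies (a), (b) and (d). For (c), the non-free places of a binary column $\alpha$ can only be influenced by places chosen before $\{\alpha\}$ occurs in the list $(A_n)$. Each of these influenced only finitely many places of column $\alpha$ when it was chosen. So $q\in P$, and $q\le p_n$ for all $n$.

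Since $q\wedge h\le p_{n+1}\wedge h\in D_n\cap M$ for all $h\in\Omega(E_n)$, the condition $q$ is $M$-generic and reads every name for a real in $M$. If $D_{2n}$ consists of the conditions deciding $\tau(n)$, then $q$ leaves at most $3^{2n}$ possibilities for $\tau(n)$. This is the Sacks property, which together with CH gives $\cofN=\aleph_1$.

Finally, there are only $\lambda^{\aleph_0}$ pairs $(p,\varphi)$. The $s_\alpha$ are pairwise different, so in the extension $2^{\aleph_0}\ge\lambda$, and hence $2^{\aleph_0}\ge(\lambda^{\aleph_0})^V$.
\end{proof}

\begin{Lem}\label{lem:lower}
$P$ forces $\rr\ge\rho$, $\rr_\sigma\ge(\rho^{\aleph_0})^V$ and $\loc\ge\lambda$.
\end{Lem}

\begin{proof}
Assume that $p$ reads $\tau$ by $\varphi$, and that $\alpha\notin N^p$.

First let $\tau$ be a name for an infinite subset of $\omega$, and let $\alpha$ be binary. We claim that $p$ forces that $c_\alpha$ is not almost constant on $\tau$. Suppose that $q\le p$ forces $c_\alpha$ to have value $\epsilon$ on $\tau\setminus n$, where $\alpha\in N^q$. Choose a free place $(\alpha,i)$ of $q$ that influences no other place in $N^p\cup\{\alpha\}$. As $\tau$ is forced to be infinite, there are $x\in[q]$ and $j\ge\max(n,i)$ with $j\in\varphi(x\rest N^p)$. Changing the free value at $(\alpha,i)$ gives $x'\in[q]$ with the same restriction to $N^p$ and the opposite value of $c_\alpha(j)$. So a long enough finite part of $x$ or of $x'$ gives an extension of $q$ forcing $j\in\tau$ and $c_\alpha(j)\ne\epsilon$, a contradiction.

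Now let $\tau$ be a name for a binary tree, and let $\alpha$ be ternary. Suppose that $q\le p$, with $\alpha\in N^q$, forces $s_\alpha$ to be a branch of $\tau$. Choose a free place $(\alpha,i)$ that influences neither a place in $N^p$ nor an earlier place of its column. Varying the value at this place gives three points of $[q]$ with the same value $T$ of $\varphi$. Their columns $\alpha$ agree below $i$ and take all three values at $i$. So $T$ has a node with three successors, and some extension of $q$ forces the same for $\tau$, a contradiction.

Thus in the extension, each infinite set $w$ has an $N_w\in\K$ containing all $\alpha<\rho$ for which $c_\alpha$ is almost constant on $w$. Each binary tree has only countably many of the ternary $s_\alpha$ as branches. So $\rr\ge\rho$ and $\loc\ge\lambda$. If $\mathcal R$ witnesses $\rr_\sigma$, then every countable subset of $\rho$ is contained in some $N_w$ with $w\in\mathcal R$. Each $N_w$ has at most $\aleph_1$ subsets in $V$, so $|\mathcal R|\ge(\rho^{\aleph_0})^V$.
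\end{proof}

\section{Minimal supports, $\loc\le\lambda$}

Call $J\in\K$ irreducible if it is not the union of two proper subsets from $\K$. If such a $J$ is covered by finitely many members of $\K$, it is contained in one of them. By well-foundedness, every member of $\K$ is the union of a finite set and finitely many infinite irreducible sets.

In this section and the next we build a system $r$ in $\omega$ steps. At each moment a finite set $E$ of places has been \emph{treated}: each of them has been declared free, or has been given a value which is a function of the free places in $E$. An $h\in\Omega(E)$ is \emph{admissible} if it obeys these functions.

\begin{Lem}\label{lem:loc}
Let $p\in P$ and let $\tau$ be a name for an element of $3^\omega$. There are a finite $b\subseteq\lambda$, a continuous function $T$ and an extension of $p$ which forces that $T(s\rest b)$ is a binary tree with branch $\tau$. In particular, $P$ forces $\loc\le\lambda$.
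\end{Lem}

\begin{proof}
Choose $M\in\K$ minimal such that some $q\le p$ with $M\subseteq N^q$ reads $\tau$ by a function $\varphi$ that depends only on the places in $M$. By (b) we can assume that no place outside $M$ influences a place in $M$. So $\varphi$ is a function on $\Omega(F)$, where $F$ is the set of free places of $q$ in $M$. Minimality, applied to $q\wedge h$, gives:
\begin{quote}
$(*)$ If $A\subsetneq M$ is in $\K$ and $h$ is a finite assignment on $F$, then there are $z,z'\supseteq h$ in $\Omega(F)$ with $z\rest A=z'\rest A$ and $\varphi(z)\ne\varphi(z')$.
\end{quote}
Call two finite assignments \emph{separated} if they determine incomparable initial segments of the value of $\varphi$. Then:
\begin{quote}
$(**)$ If $A\subsetneq M$ is in $\K$ and $E\subseteq F$ is finite, then there are assignments $w_0,w_1$ on a common finite subset of $F\setminus E$ which agree on $A$, such that $h\cup w_0$ and $h\cup w_1$ are separated for all $h\in\Omega(E)$.
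\end{quote}
To see this, extend $w_0$ and $w_1$ for one $h$ at a time. Take $z,z'\supseteq h\cup w_0$ as in $(*)$, and let $z''$ result from $z$ by replacing $w_0$ with $w_1$. All three agree on $A$, and $\varphi(z'')$ differs from $\varphi(z)$ or from $\varphi(z')$. Long enough finite parts of the corresponding pair extend $w_0$ and $w_1$ as required.

Let $b\subseteq M$ be finite such that each $\alpha\in M\setminus b$ lies in an infinite irreducible $J\subseteq M$. List the subsets of $M$ in $\K$ as $(A_n)$. We build a system $r$ on $F$. At step $n$, give the $n$-th place of $F$ the value $0$ if it is untreated. Then take a column $\alpha\in M$, each one at infinitely many steps. If $\alpha\in b$, declare an untreated place of column $\alpha$ free. Otherwise choose an infinite irreducible $J$ with $\alpha\in J\subseteq M$, and set
\[
A=b\cup\{\alpha\}\cup\bigcup\{A_j:\ j\le n,\ J\not\subseteq A_j\}.
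\]
Then $J\not\subseteq A$. Apply $(**)$ to $A$ and the set $E$ of treated places to get $w_0,w_1$. If $\alpha$ is binary, set $u_0=w_0$ and $u_1=w_1$. If $\alpha$ is ternary, apply $(**)$ again, to $E\cup\dom(w_0)$, to get $v_0,v_1$, and set
\[
u_0=w_0\cup v_0,\qquad u_1=w_1\cup v_0,\qquad u_2=w_1\cup v_1.
\]
Declare a further place $k$ of column $\alpha$ free. Give the places in $\dom(u_0)$ the values $u_l$, where $l$ is the value at $k$.

The place $k$ influences no other place in $A$. The set $A$ contains $\alpha$ and each $A_j$ with $j\le n$ and $\alpha\notin A_j$. Also, each free place influences only finitely many places. So $r$ is a system. The places in $b$ are free or constant, and they influence no other places.

For $y\in\{z\rest b:z\in[r]\}$, let $T(y)$ be the tree of initial segments of the reals $\varphi(z)$ with $z\in[r]$ and $z\rest b=y$. It depends continuously on $y$. To see that it is binary, take three different such $z$. Consider the first step after which they do not all agree. There they extend the same admissible $h$ and do not all have the same value at $k$. The separated pair $h\cup w_0$, $h\cup w_1$, or else the separated pair $h\cup u_1$, $h\cup u_2$, divides them into two nonempty groups. So two of the three reals $\varphi(z)$ have a common initial segment that the third does not have.

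Extend $r$ by leaving the places of $F^q\setminus F$ free. Then $q\circ r$ is as required. By CH there are only $\lambda$ pairs $(b,T)$.
\end{proof}

\section{A partition theorem, $\rr\le\rho$}

Let $\Pi$ be a countable set. Let $\LL=\{L_0,L_1,\dots\}$ be a family of subsets of $\Pi$ which contains $\Pi$ and the finite sets, is closed under $\cup$ and $\cap$, and has no infinite strictly decreasing sequence. Write $\Pi$ as an increasing union of finite sets $\Pi_n$. A \emph{stem} is a finite partial function from $\Pi$ to $\omega$.

\begin{Def}
Let $I\subseteq\Pi$ and let $\sigma$ be a stem with $\dom(\sigma)\subseteq I$. A $(\sigma,n)$-map on $I$ is a function $\psi:\omega^I\to\omega^I$ such that for all $a$:
\begin{itemize}
\item $\psi(a)\supseteq\sigma$.
\item $\psi(a)(\pi)=a(\pi)$ whenever $\pi\in(\Pi_n\cap I)\setminus\dom(\sigma)$ and $a(\pi)<n$.
\item For $j<n$, $\psi(a)\rest L_j$ depends only on $a\rest L_j$.
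\end{itemize}
\end{Def}

\begin{Thm}\label{thm:HL}
For every $f:\omega^\Pi\to2$ there are a stem $\sigma$ and an $\epsilon<2$ such that for each $n$, $f$ has constant value $\epsilon$ on the range of some $(\sigma,n)$-map.
\end{Thm}

If $\LL$ is generated by the finite sets and a finite partition of $\Pi$, this is a dense set form of the Halpern--L\"auchli theorem. The two steps in Case~B below are modeled on the exchange of quantifiers in the original proof~\cite{HL}.

\begin{proof}
We work in an ultrapower by a nonprincipal ultrafilter on $\omega$, which is $\aleph_1$-saturated. The letters $\sigma$, $n$, $I$ always denote standard objects, and $X_I$ is the ultrapower of $\omega^I$. A \emph{$\sigma$-map} is an internal function which is a $(\sigma,n)$-map for all $n$. An internal $X\subseteq X_I$ is \emph{$\sigma$-large} if it contains the range of a $\sigma$-map. By saturation it is enough that it contains the range of an internal $(\sigma,n)$-map for each $n$. \emph{Large} means $\emptyset$-large. We note:
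\begin{itemize}
\item The intersection of a decreasing $\omega$-sequence of large sets contains a large set, again by saturation.
\item If $\psi$ is a $\sigma$-map and $\psi'$ is a $\sigma'$-map, then $\psi\circ\psi'$ is a $\sigma''$-map, where $\sigma''=\sigma\cup\sigma'\rest(I\setminus\dom(\sigma))$.
\item The product of a $\sigma$-map and a $\sigma'$-map on disjoint sets is a $(\sigma\cup\sigma')$-map.
\end{itemize}

A \emph{dense family on $B\in\LL$} consists of a $\sigma$-closed preorder $Q$ and internal sets $G_q\subseteq X_B$ for $q\in Q$, such that $q'\le q$ implies $G_{q'}\supseteq G_q$, and such that for all $q$, all $\sigma$ and all $\sigma$-large $X\subseteq X_B$ there is a $q'\le q$ with $G_{q'}\cap X\ne\emptyset$. We prove by induction on $B$:
\begin{quote}
$(\dagger)$ For every dense family on $B$ and every $q$, there is a $q'\le q$ such that $G_{q'}$ is large.
\end{quote}
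This suffices. If the set of points of color $1$ in $X_\Pi$ is $\sigma$-large for no $\sigma$, then the set of points of color $0$ forms a constant dense family, so it is large. In either case the theorem follows by \L o\'s's theorem.

The preimage of a dense family under a $\sigma$-map is a dense family. So $(\dagger)$ for $B$ also shows that $G_{q'}\cap X$ can be made large, for any given large $X$.

The case $B=\emptyset$ is trivial. Otherwise choose $B_1\in\LL$ minimal such that $B=B_0\cup B_1$ for some $B_0\subsetneq B$ in $\LL$. Fix such a $B_0$ and set $J=B\setminus B_0$. If $J\subseteq L\cup L'$ with $L,L'\in\LL$, then $J\subseteq L$ or $J\subseteq L'$. For otherwise $B_0\cup(L\cap B)$ and $B_1\cap L'$ would contradict minimality. In particular $J$ is a singleton or infinite.

\textbf{Case A:} $J$ is a singleton.
For $j\in\omega$, the sections $G^j_q=\{x\in X_{B_0}:(x,j)\in G_q\}$ form a dense family on $B_0$. By induction we find $q\ge q_0\ge q_1\ge\cdots$ such that $\bigcap_{j\le n}G^j_{q_n}$ is large for each $n$. Let $q'$ be a lower bound. Take an $\emptyset$-map into this intersection. Its product with $j\mapsto\min(j,n)$ is an $(\emptyset,n)$-map into $G_{q'}$.

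\textbf{Case B:} $J$ is infinite.

\emph{Step 1: For every dense family on $B$ and every $q$, there are $q'\le q$ and $x\in X_{B_0}$ such that $\{y\in X_J:(x,y)\in G_{q'}\}$ is large.}
Set
\[
A_n=B_0\cup(\Pi_n\cap B)\cup\bigcup\{L_j\cap B:\ j<n,\ J\not\subseteq L_j\}.
\]
This is a proper subset of $B$ in $\LL$. The projections of the $G_q$ to $X_{A_n}$ form a dense family. By induction and $\sigma$-closure there is a $q'\le q$ such that for each $n$, the projection of $G_{q'}$ contains the range of an $\emptyset$-map $\psi_n$ on $A_n$.

Fix the input of $\psi_n$ on $B_0$ to be $0$. Since $B_0\in\LL$, the output on $B_0$ is then a fixed $x_n$. For $a\in X_J$, apply $\psi_n$ to $0\cup a\rest A_n$. Extend the result to a point $(x_n,\chi(a))$ of $G_{q'}$, using an internal choice function. Then $\chi$ is an $(\emptyset,n)$-map on $J$, because $\Pi_n\cap J\subseteq A_n$, and for $j<n$ either $J\subseteq L_j$ or $L_j\cap J\subseteq A_n$. So the section of $G_{q'}$ at $x_n$ contains the range of an $(\emptyset,n)$-map. By saturation, a single $x$ works for all $n$.

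\emph{Step 2.} Let $Q'$ consist of the pairs $(q,Y)$ with $q\in Q$ and $Y\subseteq X_J$ large, ordered by $\le$ and inclusion. It is $\sigma$-closed. Set
\[
G'_{(q,Y)}=\{x\in X_{B_0}:\{x\}\times Y\subseteq G_q\}.
\]
This is a dense family on $B_0$. Indeed, let $(q,Y)$ be given, let $\psi$ be a $\sigma$-map into $X\subseteq X_{B_0}$, and let $\psi'$ be an $\emptyset$-map into $Y$. Apply Step~1 to the preimage of $(G_q)$ under $\psi\times\psi'$. We get $q'\le q$, a point $x$ and a large $Y'$ with $\{\psi(x)\}\times\psi'[Y']\subseteq G_{q'}$. Then $(q',\psi'[Y'])\le(q,Y)$, and $\psi(x)\in X\cap G'_{(q',\psi'[Y'])}$.

By induction, $G'_{(q',Y)}$ is large for some $(q',Y)\le(q,X_J)$. So $G_{q'}\supseteq G'_{(q',Y)}\times Y$ is large.
\end{proof}

\begin{Lem}\label{lem:reap}
Let $p\in P$ and let $\tau$ be a name for an element of $2^\omega$. There are a finite $b\subseteq\rho$, a continuous function $Y$ and an extension of $p$ which forces that $Y(s\rest b)$ is an infinite set on which $\tau$ is constant. In particular, $P$ forces $\rr\le\rho$.
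\end{Lem}

\begin{proof}
We can assume that $p$ reads $\tau$ by $\varphi:\Omega(F)\to2^\omega$, where $F=F^p$. Fix a nonprincipal ultrafilter $U$ on $\omega$, and let $f(z)$ be the $U$-limit of the sequence $\varphi(z)$.

\textbf{Applying the partition theorem.} Partition $F$ into blocks. The free places of a binary column form one block, and each free place of a ternary column is a block by itself. Let $\Pi$ be the set of blocks. For $A\in\K$, let $\Pi_A$ be the set of blocks lying in $A$. The sets $\Pi_A\cup u$, with $A\in\K$ and $u\subseteq\Pi$ finite, form a family $\LL$ as in Theorem~\ref{thm:HL}. (In a decreasing sequence we can take the sets $A$ to be decreasing, so they stabilize, and then the finite parts stabilize.)

For $z\in\Omega(F)$, let $\Sigma(z)$ consist of those $x\in\Omega(F)$ that differ from $z$ only finitely on each block. Let $u\subseteq\Pi$ be finite and $\epsilon<2$. Call $z$ \emph{$(u,\epsilon)$-good} if the following holds. For all finite $u'\subseteq\Pi$, all finite $\mathcal A\subseteq\K$, and all finite $X\subseteq\Sigma(z)$ whose members agree with $z$ on the blocks in $u$, there is a $\psi:X\to\Omega(F)$ such that
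\begin{itemize}
\item $f(\psi(x))=\epsilon$;
\item $\psi(x)$ agrees with $x$ on the blocks in $u'$;
\item $\psi(x)\rest A$ depends only on $x\rest A$, for each $A\in\mathcal A$.
\end{itemize}
The set $\Sigma(z)$ is a product, indexed by $\Pi$, of countable sets. Enumerate these sets, apply Theorem~\ref{thm:HL} to $f$, and change $z$ to agree with the resulting stem. This does not change $\Sigma(z)$. So every $z$ has a finite modification which is $(u,\epsilon)$-good for some $u$ and $\epsilon$.

By the Baire category theorem there are $u$, $\epsilon$ and a finite assignment $\sigma$ on $F$ such that the $(u,\epsilon)$-good points are dense among the extensions of $\sigma$. We can assume that $\dom(\sigma)$ contains the ternary blocks in $u$. Let $b$ be the set of columns of the binary blocks in $u$.

\textbf{Building the system.} List the subsets of $N^p$ in $\K$ as $(A_n)$. We build a system $r$ on $F$, in which all places in $b$ will be free or constant. We begin by giving the places in $\dom(\sigma)$ the values $\sigma$. At step $n$, give the $n$-th place of $F$ the value $0$ if it is untreated. Take a column of $N^p$, each one at infinitely many steps, and declare its first untreated place in $F$ free. Then do the following for each assignment $h$ to the places in $b$ that have so far been declared free.

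Let $E$ be the current set of treated places. Choose a $(u,\epsilon)$-good $z$ which extends $\sigma$, $h$ and the constants already assigned in $b$. For admissible $a\in\Omega(E)$, let $x_a$ agree with $a$ on the places of $E$ outside $b$, and with $z$ everywhere else. Let $u'$ contain all blocks that meet $E$, and the blocks of all binary columns $\alpha$ such that $\alpha\in b$ or $\{\alpha\}\in\{A_0,\dots,A_n\}$. Take $\psi$ as in the definition of goodness, for $u'$, $\mathcal A=\{A_0,\dots,A_n\}$ and the points $x_a$.

There are only finitely many $a$. So there is an $m_{n,h}\ge n$ with $\varphi(\psi(x_a))(m_{n,h})=\epsilon$ for all $a$. Choose a finite $E'\supseteq E$ such that $\varphi(x)(m_{n,h})$ depends only on $x\rest E'$. Give each place $t\in E'\setminus E$ the value $\psi(x_a)(t)$, as a function of $a$. If $a$ extends $h$, then $\psi(x_a)$ extends $a$. So every $x$ which extends $h$ and is admissible on $E'$ satisfies $\varphi(x)(m_{n,h})=\epsilon$.

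We check that $r$ is a system. A non-free place in $A_j$ that is treated at a step $n\ge j$ is a function of places in $A_j$ treated earlier. So the free places outside $A_j$ that influence $A_j$ were all treated before step $j$. This gives (b). Once the block of a binary column is always in $u'$, the new non-free places of that column are constant, which gives (c). A place is declared free only after all earlier places of its column have been treated, which gives (d).

Let $Y(y)$ be the set of all $m_{n,h}$ such that $h$ is an assignment of step $n$ and $h\subseteq y$. This set is infinite and depends continuously on $y$. The condition $p\circ r$ forces that $\tau$ has value $\epsilon$ on $Y(s\rest b)$. By CH there are only $\rho$ pairs $(b,Y)$.
\end{proof}

By properness, $P$ forces $\cof([\rho]^{\aleph_0})\le(\rho^{\aleph_0})^V$. So Lemmas~\ref{lem:BJ}, \ref{lem:lower} and~\ref{lem:reap} give $\rr_\sigma=\homm=(\rho^{\aleph_0})^V$. This completes the proof of Theorem~\ref{thm:forcing}.

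\section{The ground model}\label{sec:ground}

\begin{Def}
Let $\nu$ be regular and uncountable. A $\nu$-square on $\theta$ is a sequence $(C_\delta)_{\delta\in S}$, where $S$ is a set of limit ordinals below $\theta$ that contains all those of cofinality $\nu$, such that:
\begin{itemize}
\item $C_\delta$ is closed and unbounded in $\delta$, of order type at most $\nu$.
\item If $\eta<\delta$ is a limit point of $C_\delta$, then $\eta\in S$ and $C_\eta=C_\delta\cap\eta$.
\end{itemize}
\end{Def}

Theorem~\ref{thm:ground} follows from the next two lemmas.

\begin{Lem}
Let $2\le m<\omega$. Relative to a strong cardinal, it is consistent that CH holds, $\aleph_\omega^{\aleph_0}=\aleph_{\omega+m}$, and there is an $\omega_1$-square on $\aleph_{\omega+m}$.
\end{Lem}

\begin{proof}
Let $V$ be the minimal extender model with a strong cardinal $\kappa$. It satisfies GCH and Jensen's global square principle~\cite{SZ,Ze}. That is, each singular limit ordinal $\alpha$ has a club $D_\alpha$ of order type less than $\alpha$, and each limit point $\eta<\alpha$ of $D_\alpha$ is singular with $D_\eta=D_\alpha\cap\eta$.

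As is well known, this gives a $\nu$-square on all ordinals, for every regular $\nu>\omega$. Set $C_\alpha=\alpha$ for limit $\alpha\le\nu$. For singular $\alpha>\nu$, let $\xi<\alpha$ be the order type of $D_\alpha\setminus(\nu+1)$. If $C_\xi$ is defined, let $C_\alpha$ be its image under the increasing enumeration of $D_\alpha\setminus(\nu+1)$. By induction the sequence is coherent, and $C_\alpha$ is defined whenever $\cf(\alpha)=\nu$.

Now use the extender based Prikry forcing with interleaved collapses of Gitik and Magidor~\cite{GM}; see also~\cite[Section 4]{Gi}. In the extension $W$ we have $\kappa=\aleph_\omega$, GCH holds below $\kappa$, $2^\kappa=\kappa^{+m}$, and the cardinals above $\kappa$ are preserved. The forcing adds a cofinal sequence $(\kappa_n)$ in $\kappa$. Each bounded subset of $\kappa$ is added by a finite product of the interleaved Levy collapses, and these preserve $\kappa_n^{+m}$ and $\kappa_n^{+m+1}$.

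Set $\nu=(\kappa_1^{+m})^V$. Each of these finite products is the product of a forcing of size less than $\nu$ and a $\nu^+$-closed forcing. So a $V$-regular cardinal in $(\nu,\kappa)$ has cofinality greater than $\nu$ in $W$. Hence an ordinal below $\kappa^{+m}$ has cofinality $\nu$ in $W$ only if it has cofinality $\nu$ in $V$. Finally, collapse the $W$-predecessor of $\nu$ to $\omega$ with finite conditions. Then $\nu=\omega_1$, CH holds, we still have $\aleph_\omega^{\aleph_0}=\aleph_{\omega+m}$, and the $\nu$-square from $V$ is an $\omega_1$-square on $\aleph_{\omega+m}$.
\end{proof}

The next proof adapts Shelah's analysis of elementary submodels by their characteristic functions (see~\cite{AM}) to intersections of countable models.

\begin{Lem}
Assume that CH holds, that $\theta=\aleph_\omega^{\aleph_0}<\aleph_{\omega+\omega}$, and that $(C_\delta)_{\delta\in S}$ is an $\omega_1$-square on $\theta$. Then there is a Noetherian family on $\theta$.
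\end{Lem}

\begin{proof}
\textbf{Scales.} We use two facts of pcf theory~\cite[Chapter 24]{Je}. First, $\operatorname{pcf}\{\aleph_n:n<\omega\}$ has only finitely many elements above $\aleph_\omega$. Their generators give a partition of $\omega\setminus2$ into finitely many infinite sets $b_l$, such that $\prod_{n\in b_l}\omega_n$ has a scale modulo finite sets of some regular length $\theta_l\in(\aleph_\omega,\theta]$. Second, a $<^*$-increasing sequence of ordinal functions on a countable set has an exact upper bound if its length has cofinality greater than $2^{\aleph_0}$.

So we can recursively choose scales $(f^l_\gamma)_{\gamma<\theta_l}$ such that $f^l_\delta$ is the pointwise supremum of $\{f^l_\gamma:\gamma\in C_\delta\}$ if $\delta\in S$, and an exact upper bound of its predecessors if $\cf(\delta)>\omega_1$. Set $f^l_{\theta_l}(n)=\omega_n$. Along the limit points of any $C_\delta$, the functions are pointwise nondecreasing. We claim:
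\begin{quote}
$(*)$ If $Y$ is countable and $\beta\le\theta_l$ has uncountable cofinality, then there is a $\gamma<\beta$ with $Y\cap f^l_\beta(n)\subseteq f^l_\gamma(n)$ for almost all $n\in b_l$.
\end{quote}
If $\cf(\beta)=\omega_1$, a large enough limit point of $C_\beta$ works. Otherwise, by CH and exactness, a single $f^l_\gamma$ with $\gamma<\beta$ eventually dominates all $g<^*f^l_\beta$ with values in $Y\cup\{0\}$, and this $\gamma$ works.

\textbf{Good models.} Consider countable elementary submodels $M$ of a large $H(\chi)$, equipped with a well-order and with constants for the square and the scales. They contain all infinite cardinals up to $\theta$. Call $M$ \emph{good} if for each $\beta\in M\cap(\theta+1)$ of uncountable cofinality, the ordinal $\delta=\sup(M\cap\beta)$ satisfies:
\begin{enumerate}
\item[(G1)] $\delta\in S$ and $C_\delta\subseteq M$.
\item[(G2)] If $\beta\le\theta_l$, then $M\cap f^l_\beta(n)\subseteq f^l_\delta(n)$ for almost all $n\in b_l$.
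\end{enumerate}
We show that every countable subset of $\theta$ is contained in a good model. Take a continuous chain $(M_i)_{i<\omega_1}$ with $M_i\in M_{i+1}$, whose first member contains the given set. By taking a diagonal intersection, it is enough to show that for each relevant $\beta\in\bigcup_iM_i$, club many $M_i$ satisfy (G1) and (G2) for $\beta$.

The ordinals $\delta_i=\sup(M_i\cap\beta)$ eventually form a strictly increasing continuous sequence. Its limit $\delta^*$ is in $S$. Let $E$ be a club of $i$ such that $\beta\in M_i$ and $\delta_i$ is a limit point of $C_{\delta^*}$. For $j\in E$, the countable set $C_{\delta_j}$ is contained in $M_{j+1}$. So (G1) holds at the limit points of $E$.

For (G2), let $j\in E$ and let $j'$ be the next element of $E$. By $(*)$ and elementarity, there is an $n_j$ with $M_j\cap f^l_\beta(n)\subseteq f^l_{\delta_{j'}}(n)$ for all $n\ge n_j$ in $b_l$. Unboundedly many $j$ have the same $n_j$. If $i$ is a limit of such $j$, then $f^l_{\delta_{j'}}\le f^l_{\delta_i}$ pointwise for these $j<i$. So $M_i$ satisfies (G2).

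\textbf{Intersections.} Let $\K_0$ consist of the sets $Z=\theta\cap M_1\cap\dots\cap M_k$, where $k\ge1$ and the $M_i$ are good. Let $\overline M$ be the closure of $M\cap\theta$ in the order topology, which is countable. Fix $Z$ as above and set $Z'=\bigcap_i\overline{M_i}$. A point $\delta\in\overline{M_i}\setminus M_i$ has the form $\sup(M_i\cap\beta)$, where $\beta=\min(M_i\setminus\delta)$ has uncountable cofinality. So (G1) applies to $\delta$. We note three facts.

(1) \emph{If $\mu<\theta$ is an uncountable cardinal and $\delta\in Z'\cap\mu^+$, then $Z\cap\delta$ is determined by $\delta$ and $Z\cap\mu$.} For $0<\eta<\mu^+$, let $e_\eta:\mu\to\eta$ be the least surjection. If $\eta\in Z$, then $Z\cap\eta=e_\eta[Z\cap\mu]$. If $\delta\in S$ has countable cofinality, then $C_\delta\subseteq M_i$ for all $i$, whether or not $\delta\in M_i$. So $Z\cap\delta=\bigcup_{0<\eta\in C_\delta}e_\eta[Z\cap\mu]$. Every other $\delta\in Z'$ belongs to $Z$.

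(2) \emph{If $\beta\in Z'\cap\theta_l$, then $f^l_\beta(n)\in Z'$ for all $n\in b_l$.} For each $i$, either $\beta\in M_i$, or $f^l_\beta(n)$ is the supremum of the subset $\{f^l_\gamma(n):\gamma\in C_\beta\}$ of $M_i$.

(3) \emph{Let $\beta_l<\theta_l$ be least such that $Z\cap\omega_n\subseteq f^l_{\beta_l}(n)$ for almost all $n\in b_l$. Then $\beta_l\in Z'$.} Suppose that $\beta_l\notin\overline{M_i}$. Then $\beta=\min(M_i\setminus\beta_l)\le\theta_l$ has uncountable cofinality, and $\delta=\sup(M_i\cap\beta)<\beta_l$. By (G2), $Z\cap\omega_n\subseteq M_i\cap f^l_\beta(n)\subseteq f^l_\delta(n)$ for almost all $n\in b_l$. This contradicts minimality.

A \emph{code} for $Z$ consists of the following finitely many ordinals:
\begin{itemize}
\item the $\beta_l$;
\item an $n_0\ge1$ such that $Z\cap\omega_n\subseteq f^l_{\beta_l}(n)$ for all $l$ and all $n>n_0$ in $b_l$;
\item the ordinals $\sup(Z\cap\mu)$, for $\mu\in\{\omega_1,\dots,\omega_{n_0}\}$ and for the cardinals $\mu\in(\aleph_\omega,\theta]$.
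\end{itemize}
All of them are in $Z'$. The code determines $Z\cap\omega_1$, which is an ordinal. For each successor cardinal $\mu^+\in[\omega_2,\theta]$ it provides, using (2) and (3), a $\delta\in Z'\cap\mu^+$ with $Z\cap\mu^+=Z\cap\delta$. By (1) and induction on cardinals, the code therefore determines $Z$.

If $Z\in\K_0$ is contained in a good $M$, we can include $M$ among the $M_i$. Then $Z$ has a code consisting of elements of $\overline M$. So there are only countably many such $Z$. Along a decreasing sequence in $\K_0$, the $\beta_l$ are eventually constant. From then on the same $n_0$ works, and the finitely many suprema are eventually constant too. So the sequence stabilizes.

\textbf{Unions.} Let $\K$ consist of the finite unions of finite subsets of $\theta$ and members of $\K_0$. Only well-foundedness remains to be checked. Suppose that $K_0\supsetneq K_1\supsetneq\cdots$ are in $\K$. Pick $\alpha_n\in K_n\setminus K_{n+1}$, and a nonprincipal ultrafilter on $\theta$ containing $\{\alpha_n:n\in\omega\}$. Each $K_n$ is in the ultrafilter, and so is some $Z_n\subseteq K_n$ from $\K_0$. The sets $Z_0\cap\dots\cap Z_n$ stabilize. Their final value is in the ultrafilter but contains no $\alpha_n$, a contradiction.
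\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} U.~Abraham and M.~Magidor, \emph{Cardinal arithmetic}, Handbook of Set Theory, Springer, 2010.

\bibitem{BJ} T.~Bartoszy\'nski and H.~Judah, \emph{Set Theory: On the Structure of the Real Line}, A K Peters, 1995.

\bibitem{Bl93} A.~Blass, \emph{Simple cardinal characteristics of the continuum}, Set Theory of the Reals, Israel Math. Conf. Proc. 6 (1993), 63--90.

\bibitem{Bl10} A.~Blass, \emph{Combinatorial cardinal characteristics of the continuum}, Handbook of Set Theory, Springer, 2010.

\bibitem{Br} J.~Brendle, \emph{Around splitting and reaping}, Comment. Math. Univ. Carolin. 39 (1998), 269--279.

\bibitem{CKM} M.~A. Cardona, L.~D. Klausner and D.~A. Mej\'ia, \emph{Continuum many different things: localisation, anti-localisation and Yorioka ideals}, arXiv:2110.11614.

\bibitem{DJ} A.~Dodd and R.~Jensen, \emph{The covering lemma for $K$}, Ann. Math. Logic 22 (1982), 1--30.

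\bibitem{GG} P.~Gartside and T.~Gilton, \emph{The cofinality of generating families}, arXiv:2602.02211.

\bibitem{Gi} M.~Gitik, \emph{Prikry-type forcings}, Handbook of Set Theory, Springer, 2010.

\bibitem{GM} M.~Gitik and M.~Magidor, \emph{The singular cardinal hypothesis revisited}, Set Theory of the Continuum, MSRI Publ. 26, Springer, 1992, 243--279.

\bibitem{GKMS} M.~Goldstern, J.~Kellner, D.~A. Mej\'ia and S.~Shelah, \emph{Cicho\'n's maximum without large cardinals}, J. Eur. Math. Soc. 24 (2022), 3951--3967.

\bibitem{GKS} M.~Goldstern, J.~Kellner and S.~Shelah, \emph{Cicho\'n's maximum}, Ann. of Math. 190 (2019), 113--143.

\bibitem{GS} M.~Goldstern and S.~Shelah, \emph{Many simple cardinal invariants}, Arch. Math. Logic 32 (1993), 203--221.

\bibitem{HL} J.~D. Halpern and H.~L\"auchli, \emph{A partition theorem}, Trans. Amer. Math. Soc. 124 (1966), 360--367.

\bibitem{Je} T.~Jech, \emph{Set Theory}, third edition, Springer, 2003.

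\bibitem{Ke} J.~Kellner, \emph{Even more simple cardinal invariants}, Arch. Math. Logic 47 (2008), 503--515.

\bibitem{KS} J.~Kellner and S.~Shelah, \emph{Creature forcing and large continuum: the joy of halving}, Arch. Math. Logic 51 (2012), 49--70.

\bibitem{NR} L.~Newelski and A.~Ros\l anowski, \emph{The ideal determined by the unsymmetric game}, Proc. Amer. Math. Soc. 117 (1993), 823--831.

\bibitem{SZ} E.~Schimmerling and M.~Zeman, \emph{Characterization of $\square_\kappa$ in core models}, J. Math. Log. 4 (2004), 1--72.

\bibitem{Sh420} S.~Shelah, \emph{Advances in cardinal arithmetic}, Finite and Infinite Combinatorics in Sets and Logic, Kluwer, 1993, 355--383.

\bibitem{Sh700} S.~Shelah, \emph{Two cardinal invariants of the continuum ($\mathfrak d<\mathfrak a$) and FS linearly ordered iterated forcing}, Acta Math. 192 (2004), 187--223.

\bibitem{To} S.~Todorcevic, \emph{Walks on Ordinals and Their Characteristics}, Birkh\"auser, 2007.

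\bibitem{Ze} M.~Zeman, \emph{Global square sequences in extender models}, Ann. Pure Appl. Logic 161 (2010), 956--985.

\end{thebibliography}

\end{document}
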